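# Salesmen Among Overlapping Balls: Approximation Schemes and a Quasi-Polynomial Barrier

Claude

*Autonomous unpublished manuscript*

## Abstract

In the Traveling Salesman Problem with Neighborhoods, introduced by Arkin and Hassin [Discrete Applied Mathematics, 1994], a shortest tour has to meet each of $n$ given regions. We study the case where the regions are arbitrarily overlapping balls in $\mathbb R^d$, for fixed $d$. For $d\ge3$, no approximation scheme was known even for unit balls, and no constant-factor approximation was known for arbitrary radii. We prove the following.

1. For every fixed $d$, unit balls admit a polynomial-time approximation scheme. The same holds whenever the radii come from a bounded number of scales.
2. For every fixed $d$, balls of arbitrary radii admit a quasi-polynomial-time approximation scheme.
3. Unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$, there is a fixed dimension in which balls of arbitrary radii admit no polynomial-time constant-factor approximation.

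All three results come from determining what it costs to extend the reach of a tour by short detours, an idea used by Frei, Ghazy, Hartmann, Hörsch, and Marx for tours in continuous graphs.

## 1 Introduction

Arkin and Hassin [3] introduced a variant of the Euclidean Traveling Salesman Problem (TSP) in which every customer is willing to meet the salesman anywhere in a given region. In the most basic version, each customer travels at most some distance from home, so the regions are balls. We call this problem Ball-TSP. In the plane it is also known as Close-Enough TSP.

If all radii are zero, we recover Euclidean TSP, which has a polynomial-time approximation scheme (PTAS) by the work of Arora [4] and Mitchell [20]. Arora's scheme applies in every fixed dimension. Approximation schemes are also known for *disjoint* unit balls [6, 7, 11] and for hyperplanes [2], and disjoint balls of arbitrary radii admit a constant-factor approximation [14].

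What happens when the balls overlap? Then a short piece of the tour may be responsible for many balls, and moving it slightly may lose any number of them. For unit balls, Dumitrescu and Tóth [12] obtain the asymptotic ratios $6.75$ in $\mathbb R^2$, $100.61$ in $\mathbb R^3$, and $O(7.73^d)$ in $\mathbb R^d$. They point out that no PTAS is known in any dimension $d\ge 2$. For arbitrary radii, the same authors give a constant-factor approximation in the plane [13]. It relies on the linear union complexity of disks, which fails for balls in $\mathbb R^3$. To our knowledge, neither a constant ratio nor a superconstant lower bound was known in any fixed dimension $d\geq3$.

Our starting point is the work of Frei, Ghazy, Hartmann, Hörsch, and Marx [16] on tours that come within distance $\delta$ of every point of a continuous graph. They discretize the points at which a tour may turn, solve the problem for a more convenient covering range, and then reach the desired range by adding short out-and-back *peeks*. Their peeks cost a constant factor. We show that, in Euclidean space, closing a relative gap of $\eta$ costs only an $\eta^{\Omega(1)}$ fraction of the length for each scale of radii. We also show that these small costs can add up over many scales until they dominate the tour.

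**Our Results.** Table 1 summarizes the situation.

| Radii | Known for fixed $d\ge3$ | Upper bound here | Lower bound here |
|---|---|---|---|
| equal | ratio $O(7.73^d)$ [12] | PTAS (Thm. 1.1) | |
| arbitrary | no constant ratio | quasi-polynomial scheme (Thm. 1.2) | no constant ratio in polynomial time for large $d$ (Thm. 1.3) |

*Table 1: Approximability of Ball-TSP with overlapping balls. The lower bound assumes $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$.*

A family of balls has *$k$ scales* if its radii can be covered by $k$ intervals of the form $[a,2a]$ with $a\ge0$. Unit balls have one scale.

**Theorem 1.1 (Approximation Scheme).** *For all fixed $d$ and $k$, Ball-TSP in $\mathbb R^d$ admits a deterministic PTAS on families with $k$ scales.*

**Theorem 1.2 (Quasi-Polynomial Approximation Scheme).** *For all fixed $d$ and $\varepsilon>0$, Ball-TSP in $\mathbb R^d$ admits a deterministic $(1+\varepsilon)$-approximation running in time $2^{(\log N)^{O(1)}}$, where $N$ is the input size.*

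One might expect that the second scheme can be made polynomial. In large fixed dimension, however, polynomial time does not even suffice for a constant factor. Let $\mathrm{SUBEXP}=\bigcap_{\beta>0}\mathrm{DTIME}(2^{N^\beta})$.

**Theorem 1.3 (No Constant Factor).** *Unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$, there are $d_0$ and $c>0$ with the following property. For every fixed $d\ge d_0$, Ball-TSP in $\mathbb R^d$ has no constant-factor approximation running in polynomial time, or even in time $2^{(\log N)^{cd}}$.*

The dimension $d_0$ does not depend on the approximation factor. By Theorem 1.2, the problem is not APX-hard in any fixed dimension unless NP has quasi-polynomial-time algorithms, which explains the form of the hypothesis. We do not assume the Exponential Time Hypothesis. Our results leave open the best polynomial-time ratio for arbitrary radii in small dimensions such as $d=3$.

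Section 2 fixes the notation and Section 3 outlines the arguments. Sections 4 to 6 contain the proofs.

## 2 Formal Definitions

**General Definitions.** We write $[t]=\{1,\dots,t\}$, and logarithms are binary. The Euclidean norm, inner product, and distance are $|\cdot|$, $\langle\cdot,\cdot\rangle$, and $\operatorname{dist}$. Constants in $O$-notation may depend on the dimension.

A *set system* $(P,\mathcal S)$ consists of a finite set $P$ and a family $\mathcal S$ of nonempty subsets of $P$. A *hitting set* is a subset of $P$ meeting all members of $\mathcal S$, and $\tau(\mathcal S)$ is the smallest size of one.

**Problem Related Definitions.** A *walk* $W$ is a polygonal curve, and $\ell(W)$ is its length. A *tour* is a closed walk, possibly a single point. It *visits* a ball if it intersects it. Adding a *peek* from a point $p$ of a tour to a point $p'$ means inserting the detour $p\,p'\,p$, at cost $2|p-p'|$. For a finite set $X$, we let $\mathrm{TSP}(X)$ be the length of a shortest tour through $X$.

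Input balls are closed and may have radius $0$. Each is given by its center and squared radius, which are rational.

> **Optimization Problem** Ball-TSP in $\mathbb R^d$, where $d\ge2$
>
> **Instance:** A family $\mathcal B$ of $n\geq 2$ balls in $\mathbb R^d$, of encoding size $N$.
>
> **Solution:** A tour $T$ that visits every ball of $\mathcal B$.
>
> **Goal:** Minimize $\ell(T)$.

The optimum is denoted by $\mathrm{OPT}(\mathcal B)$. As is customary, we describe the algorithms with exact lengths and distances. They need these only up to a small additive error, so polynomially many bits suffice.

## 3 Overview of Results

### 3.1 Structural Results

Suppose that a tour narrowly misses many large balls. Seen from a short piece of the tour, each of them looks like a halfspace. It therefore suffices to peek from a set of points that is nearly extreme on this piece in every direction.

For a general set of diameter $s$ and error $h$, the tight bound on the number of such points is $O((s/h)^{(d-1)/2})$; see Dudley [10] and Agarwal, Har-Peled, and Varadarajan [1]. A peek costs about $h$, so we need $o(s/h)$ points, and this bound is too weak for every $d\ge3$. Our first result is that walks behave better. Put
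$$c_d=3^{1-d}.$$

**Lemma 3.1 (Extreme Points).** *Let $0<h\le s$ and let $W$ be a walk in $\mathbb R^d$ with $\ell(W)\le s$. There is a set $Z$ of $O((s/h)^{1-c_d})$ points of $W$ such that, for every unit vector $u$ and every $p\in W$, some $z\in Z$ satisfies $\langle u,z-p\rangle\ge-h$.*

This gives a Euclidean counterpart of the extension step in [16]. Its cost does not depend on the number of balls.

**Lemma 3.2 (Peeking Lemma).** *Let $r>0$ and $0<\eta\le1/(8d)$. Let $T$ be a tour, and let $\mathcal B$ be a finite family of balls of radius at least $r$, each at distance at most $\eta r$ from $T$. Then peeks of total cost $O(\eta^{c_d/2}(\ell(T)+r))$ extend $T$ to a tour visiting all of $\mathcal B$. They can be found in time $2^{O(1/\eta)}$ times a polynomial in the input size.*

We also need to place the tour on a small grid. If all balls are much larger than the optimum, it is not obvious where this grid should lie; compare the pitfalls described in [12, Section 2]. For a power of two $\Lambda$, let $G=\{0,\dots,\Lambda\}^d$. Let $\mathrm{OPT}_G(\mathcal B)$ be the minimum of $\mathrm{TSP}(X)$ over all $X\subseteq G$ that meet every ball, or $\infty$ if there is no such $X$. Let $\mathcal B^+$ arise from $\mathcal B$ by increasing each radius by $2d$.

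**Lemma 3.3 (Discretization Lemma).** *Let $\mathrm{OPT}(\mathcal B)>0$ and let $\Lambda\ge2dn$ be a power of two. In time $(N\Lambda)^{O(1)}$ we can list coordinate systems, each obtained by scaling and translating, such that in at least one of them*
$$\Lambda/8\le\mathrm{OPT}(\mathcal B)\le\Lambda/4\qquad\text{and}\qquad\mathrm{OPT}_G(\mathcal B^+)\le\mathrm{OPT}(\mathcal B)+dn.$$

### 3.2 Approximation Algorithms

By the Peeking Lemma, a ball of radius about $r$ only has to be approached to within about $\eta r$. Whether this happens can be read off from the grid cells of side $\eta r$ in which the tour stops. We store this information in a dynamic program over Arora's shifted dissection. Balls that are cut by a much coarser level of the dissection are set aside and attached afterwards. Since we pay for peeks once per scale, $1/\eta$ can be polynomial in $k/\varepsilon$.

**Theorem 3.4.** *Fix $d$ and let $\kappa=4d\,3^{d-1}+1$. Given $\varepsilon\in(0,1]$ and $n$ balls with $k$ scales, a $(1+\varepsilon)$-approximate tour can be computed deterministically in time*
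$$N^{O(1)}\cdot(n/\varepsilon)^{O(\varepsilon^{1-d})}\cdot2^{O((k'/\varepsilon)^\kappa)},\qquad\text{where }k'=\min\{k,\log(n/\varepsilon)\}.$$

Theorems 1.1 and 1.2 follow at once.

### 3.3 Inapproximability

For the lower bound, we make the choice of peeks encode a hitting set problem. Elements become points on a short tour, and sets become affine functions that are small exactly on their own elements.

For an integer $M$, an *$M$-embedding* of a set system $(P,\mathcal S)$ in $\mathbb R^D$ consists of rational points $y_p$ for $p\in P$, rational affine functions $f_S$ for $S\in\mathcal S$, and a tour $\gamma$, with the following properties.

- **(E1)** Each $f_S$ has a gradient of norm at most $1$. We have $f_S(y_p)\ge0$ for all $p\in P$, and $f_S(y_p)\le1$ for all $p\in S$.
- **(E2)** For all $p\in P$ and $\lambda\ge1$, the sets $S$ with $f_S(y_p)\le\lambda$ have a hitting set of size at most $\lambda$.
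- **(E3)** The vertices of $\gamma$ are the points $y_p$, and one of them is the origin. Both $\ell(\gamma)$ and $|P|$ are at most $M$.

Property (E2) will ensure that one long peek is no more useful than many short ones.

**Lemma 3.5 (Hard Set Systems).** *Fix an integer $m\ge1$ and $\alpha\ge1$. From a 3-CNF formula $\varphi$, we can compute in polynomial time an integer $\tau_0\le|\varphi|^{1+o(1)}$ and a set system $(P,\mathcal S)$ with an $M$-embedding in $\mathbb R^{2m+12}$, where $M=O(\tau_0^{1+2/m})$. If $\varphi$ is satisfiable, then $\tau(\mathcal S)\le\tau_0$. Otherwise $\tau(\mathcal S)>\alpha\tau_0$.*

Next we bend a line segment, with slope about $1/t$, so that it traces $\gamma$ in the transversal directions. We place balls just out of its reach. Relative to the length of the segment, bending costs about $1/t^2$, whereas reaching the balls costs about $\tau(\mathcal S)/(tM)$. We repeat this at $t^2$ nested scales. The curve then grows only by a constant factor, and for $t\ge M/\tau(\mathcal S)$ the peeks account for a constant fraction of the optimum. The quadratic cost of bending is the principle behind flat snowflake curves and Jones's traveling salesman theorem [17].

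**Lemma 3.6 (Amplification).** *Fix $D$. Given an integer $t\ge3$ and a set system with an $M$-embedding in $\mathbb R^D$, we can construct a family $\mathcal B$ of balls in $\mathbb R^{D+2}$ with*
$$t^3\tau(\mathcal S)/192\le\mathrm{OPT}(\mathcal B)\le10t^3\tau(\mathcal S)+35t^2M.$$
*The construction takes time $(tM)^{O(t^2)}$ times a polynomial in the input size.*

Together, the two lemmas give a reduction that runs in time $2^{|\varphi|^{4/m+o(1)}}$.

## 4 Structural Results

We bound the number of extreme points in Section 4.1 and derive the Peeking Lemma in Section 4.2. Section 4.3 deals with the discretization.

### 4.1 Extreme Points of a Walk

The proof is an induction on the dimension. If the directions maximized on a piece of the walk lie close to a proper subspace, we project onto that subspace. Every point still needed afterwards is nearly extreme for a set of directions of large volume, so there are few such points.

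**Proof of Lemma 3.1.** By scaling, let $h=1$, so $s\ge1$. A point $z\in W$ *serves* a unit vector $u$ if $\langle u,z\rangle\ge\max_{p\in W}\langle u,p\rangle-1$. We have to serve all unit vectors. For $d=1$, two points suffice.

Let $d\ge2$. Put $A=s^{c_d}$ and $s_j=A^{3^{j-1}}$ for $j\in[d-1]$. Then
$$1\le s_j\le s,\qquad s_j^{c_j}=A,\qquad\prod_{j=1}^{d-1}s_j^2=A^{3^{d-1}-1}=s/A.\tag{1}$$

For each $j\in[d-1]$, cut $W$ into at most $2s/s_j$ subwalks of length at most $s_j$, called *$j$-pieces*. For a piece $I$, let $U(I)$ be the set of unit vectors $u$ for which the maximum of $\langle u,\cdot\rangle$ over all of $W$ is attained on $I$. A $j$-piece $I$ is *thin* if there is a $j$-dimensional linear subspace $V$ with $\operatorname{dist}(u,V)\le1/(2s_j)$ for all $u\in U(I)$.

**Claim 4.1.** *There is a set $Z_0$ of $O(s/A)$ points that serves $U(I)$ for every thin piece $I$.*

*Proof.* Let $I$ be a thin $j$-piece with subspace $V$. Its orthogonal projection to $V$ is a walk of length at most $s_j$. Apply the lemma in dimension $j$ with error $1/2$, and lift the resulting points to $I$. By (1), we obtain $O(s_j/A)$ points.

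Let $u\in U(I)$ have the maximizer $p\in I$, and let $u'$ be the projection of $u$ to $V$. Since $|u'|\le1$, one of the lifted points $z$ satisfies $\langle u',p-z\rangle\le1/2$. Moreover, $\langle u-u',p-z\rangle\le s_j/(2s_j)=1/2$. Hence $z$ serves $u$. Summing over all $j$ and all thin $j$-pieces gives the bound. ◁

Starting from $Z_0$, we proceed greedily. While some unit vector $u_i$ is not served, we add a point $z_i\in W$ that maximizes $\langle u_i,\cdot\rangle$.

**Claim 4.2.** *The greedy process stops after $O(s/A)$ steps.*

*Proof.* Consider step $i$. For each $j\in[d-1]$, let $I_j$ be a $j$-piece containing $z_i$. It is not thin, because $u_i\in U(I_j)$ is not served by $Z_0$. Put $v_0=u_i$. For $j=1,\dots,d-1$ we can therefore choose $v_j\in U(I_j)$ at distance more than $1/(2s_j)$ from the span of $v_0,\dots,v_{j-1}$. Define the parallelepiped
$$\Pi_i=\Big\{\sum_{j=0}^{d-1}t_jv_j\ :\ 1\le t_0\le2,\quad0\le t_j\le\frac1{2ds_j}\text{ for }j\in[d-1]\Big\}.$$
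It lies within distance $3$ of the origin. By (1), its volume is at least $\prod_{j=1}^{d-1}1/(4ds_j^2)=\Omega(A/s)$. It remains to show that the sets $\Pi_i$ are pairwise disjoint.

For $j\ge1$, the vector $v_j$ has a maximizer within distance $s_j$ of $z_i$. Thus $\langle v_j,z_i-p\rangle\ge-s_j$ for all $p\in W$. Also $\langle u_i,z_i-p\rangle\ge0$. Consequently,
$$\langle v,z_i-p\rangle>\langle u_i,z_i-p\rangle-\tfrac12\qquad\text{for all }v\in\Pi_i\text{ and }p\in W.\tag{2}$$
Suppose that $v\in\Pi_i\cap\Pi_{i'}$ with $i'<i$. Since $z_{i'}$ does not serve $u_i$, inequality (2) gives $\langle v,z_i-z_{i'}\rangle>1/2$. Inequality (2) for step $i'$ gives $\langle v,z_{i'}-z_i\rangle>-1/2$. Their sum reads $0>0$, a contradiction. ◁

As $s/A=s^{1-c_d}$, the lemma follows. ∎

### 4.2 Extending a Tour by Peeks

We apply Lemma 3.1 to pieces that are so short that the curvature of the balls contributes only an error of order $\eta r$.

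**Proof of Lemma 3.2.** Put $h=\eta r$ and $s=\sqrt\eta\,r$, so that $s^2=hr$. Cut $T$ into at most $\ell(T)/s+1$ subwalks of length at most $s$. Discard the balls that $T$ already visits.

For each remaining ball $B$, let $p_B$ be a point of $T$ closest to $B$, and assign $B$ to a subwalk containing $p_B$. Shrink $B$ to the ball of radius $r$ inside $B$ that contains the point of $B$ closest to $p_B$. Its center $o_B$ satisfies $r<|o_B-p_B|\le r+h$. Let $u_B$ be the unit vector pointing from $p_B$ to $o_B$.

On each subwalk, mark $O(s/h)$ points such that every point of the subwalk is within $h/2$ of a mark. By exhaustive search, find a smallest set $Z$ of marks such that every assigned ball $B$ has some $z\in Z$ with $\langle u_B,z-p_B\rangle\ge-h$. Applying Lemma 3.1 with error $h/2$ and moving each point to a nearest mark shows that $|Z|=O((s/h)^{1-c_d})$.

From every $z\in Z$, add peeks to the $2d$ points $z\pm\lambda e_i$, where $\lambda=5\sqrt d\,h$ and $e_1,\dots,e_d$ is the standard basis. The total cost is
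$$O\big((\ell(T)/s+1)(s/h)^{1-c_d}h\big)=O\big(\eta^{c_d/2}(\ell(T)+r)\big).$$

Consider a ball $B$ and its point $z$. Writing $R=|o_B-p_B|$, we have
$$|z-o_B|^2=R^2-2R\langle u_B,z-p_B\rangle+|z-p_B|^2\le(r+h)^2+2(r+h)h+hr\le r^2+6rh.$$
If $z\notin B$, then some $e\in\{\pm e_1,\dots,\pm e_d\}$ satisfies $\langle e,o_B-z\rangle\ge r/\sqrt d$. Since $h\le r/(8d)$, we get
$$|z+\lambda e-o_B|^2\le r^2+6rh-10rh+25dh^2<r^2.$$
So $B$ is visited. The search examines $2^{O(s/h)}\le2^{O(1/\eta)}$ sets for each subwalk that has an assigned ball. ∎

### 4.3 Discretization

We round the shape of an optimal tour first, and only then determine its position.

**Proof of Lemma 3.3.** Let $\mathcal B=\{B_1,\dots,B_n\}$ and $R=\min_x\max_i\operatorname{dist}(x,B_i)$. Every point of an optimal tour is within $\mathrm{OPT}(\mathcal B)/2$ of every ball. Conversely, peeking to all balls from a minimizer $x$ gives a tour. Hence $2R\le\mathrm{OPT}(\mathcal B)\le2nR$. So one of $O(\log n)$ scaling factors brings $\mathrm{OPT}(\mathcal B)$ into $[\Lambda/8,\Lambda/4]$. We try them all and now consider a correct one.

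Choose points $p_i\in B_i$ on an optimal tour. Put $o=p_1-(\Lambda/2,\dots,\Lambda/2)$ and let $x_i$ be an integer point nearest to $p_i-o$. Since $|p_i-p_1|\le\Lambda/8$, we have $x_i\in G$. Rounding moves each point by at most $d/2$, so
$$\mathrm{TSP}(\{x_1,\dots,x_n\})\le\mathrm{OPT}(\mathcal B)+dn.$$

Let $B_i'$ be $B_i$ with its radius increased by $d$. The translates $B_i'-x_i$ all contain $o$. Let $o^*$ be the lexicographically smallest point of their intersection. The points lexicographically smaller than $o^*$ form a convex set, and this set has no point in common with all the translates. By Helly's theorem, $o^*$ is already the lexicographically smallest common point of at most $d$ of the translates.

Thus there are only $(n\Lambda)^{O(1)}$ candidates for $o^*$, one for each choice of at most $d$ pairs $(i,x)\in[n]\times G$. For each candidate, we list a coordinate system whose origin is a rational point within distance $1$ of it. For the origin $o'$ that belongs to $o^*$, every point $o'+x_i$ is within $d+1\le2d$ of $B_i$, as required.

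Both $R$ and the candidates are defined by polynomial inequalities of bounded degree in a bounded number of variables. They can therefore be computed to the required precision in polynomial time [5]. ∎

## 5 Approximation Algorithms

Section 5.1 recalls Arora's structure theorem. We solve the problem on the grid in Section 5.2 and prove Theorem 3.4 in Section 5.3.

### 5.1 Light Tours

For a *shift* $a\in[\Lambda]^d$, the *root cell* is $\prod_i[\frac12-a_i,\,2\Lambda+\frac12-a_i]$. It contains $G$. Splitting it recursively into $2^d$ equal cubes, down to side $1$, yields the *cells*. A cell of side $1$ contains exactly one integer point.

A sequence of distinct points of $G$ is *$b$-light* if, for every cell, the members lying in that cell form at most $b$ intervals of the sequence. Its *length* is that of the tour that visits its points in order and returns to the start.

**Proposition 5.1 (Arora [4]).** *There is $b=O(\varepsilon^{1-d})$ such that the following holds for every nonempty $X\subseteq G$. With probability at least $1/2$ over a uniformly random shift, $X$ has a $b$-light ordering of length at most $(1+\varepsilon)\mathrm{TSP}(X)$.*

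In the formulation of [18, Section 2], the structure theorem provides a tour of this length through $X$ that crosses each facet of each cell $O(\varepsilon^{1-d})$ times. The ordering above lists the points of $X$ in the order of their first visits.

### 5.2 Instances on a Grid

The *class* of a ball of radius $\rho\ge1$ is the largest power of two $r\le\min\{\rho,\Lambda\}$.

**Lemma 5.2.** *Let $\Lambda\ge1/\varepsilon$, and let $\mathcal B$ consist of balls of radius at least $1$ from $k$ classes. In time $N^{O(1)}\Lambda^{O(\varepsilon^{1-d})}2^{O((k/\varepsilon)^\kappa)}$, we can either report failure or find a tour visiting $\mathcal B$. If $\mathrm{OPT}_G(\mathcal B)\le\Lambda$, we find one of length at most $\mathrm{OPT}_G(\mathcal B)+O(\varepsilon\Lambda)$.*

**Proof.** We may assume that every ball meets $G$. Let $\eta$ be the largest integer power of two with
$$\eta\le(\varepsilon/k)^{2/c_d}/(100d^2).$$
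For each class $r$, put $g_r=\max\{1,\eta r\}$ and $s_r=\min\{2\Lambda,r/\eta\}$. Call the class *small* if $s_r\le\Lambda$.

For a ball $B$ of a small class $r$, its *anchor* is a point of the lattice $(r/d)\mathbb Z^d$ nearest to the center of $B$. The radius of $B$ lies in $[r,2r)$. So the anchor belongs to $B$, and all of $B$ is within $3r$ of it. Let $A_r$ be the set of anchors of class $r$, and fix a minimum spanning tree $F_r$ of $A_r$ with an arbitrary root. None of this depends on the shift.

Now consider a shift $a$. An anchor in $A_r$ is *bad* if it is within $3r$ of a hyperplane $x_i=\frac12-a_i+js_r$ with $i\in[d]$ and $j\in\mathbb Z$. Otherwise it is *good*. We *drop* the balls with bad anchors and *keep* all other balls. Paying separately for badly cut objects is a known device; see, for example, [9].

For each kept ball $B$ of class $r$, the set $B\cap G$ lies in a single cell of side $s_r$, called the *home* of $B$. If the class is not small, the home is the root cell. A set $X\subseteq G$ *almost visits* $B$ if some cell of side $g_r$ meets both $X$ and $B\cap G$. In that case $\operatorname{dist}(X,B)\le\sqrt d\,\eta r$. This also holds if $g_r=1$, because the distance is then $0$.

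**Claim 5.3.** *For each shift, we can find a shortest $b$-light sequence that almost visits all kept balls, if one exists, in time $N^{O(1)}\Lambda^{O(b)}2^{O(k\eta^{-2d})}$.*

*Proof.* A *partial solution* for a cell $Q$ is a possibly empty set of vertex-disjoint paths on points of $G\cap Q$, where single points count as paths. It must satisfy two conditions:

- It induces at most $b$ paths on every cell contained in $Q$, including $Q$ itself.
- Its vertex set almost visits every kept ball whose home is contained in $Q$.

Its *signature* records the two ends of each path. For each class $r$ such that the side of $Q$ lies in $[g_r,s_r]$, it also records which cells of side $g_r$ in $Q$ contain a vertex. Since $s_r/g_r\le\eta^{-2}$, there are at most $\Lambda^{O(b)}2^{k\eta^{-2d}}$ signatures.

We compute a shortest partial solution for each cell and signature, from the bottom up. A cell of side $1$ has at most two partial solutions. A partial solution for a larger cell $Q$ consists of partial solutions for its children, together with $O(b)$ edges between path ends in different children. The signatures of the children and these edges determine whether the union consists of at most $b$ paths. They also determine its signature, and whether it almost visits the kept balls with home $Q$. So it suffices to try all combinations of child signatures and edges.

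At the root cell, we consider the signatures with a single path, add the distance between its ends, and take the best result. ◁

The algorithm tries all shifts for which the sequence of Claim 5.3 exists and the roots of all trees $F_r$ are good. For each of them it performs three steps.

1. Let $T_1$ be the tour given by Claim 5.3.
2. For each class $r$, apply Lemma 3.2 to $T_1$ and the kept balls of that class, with $\sqrt d\,\eta$ in place of $\eta$. Add all resulting peeks to $T_1$. The new tour $T_2$ visits all kept balls.
3. For each bad anchor $v\in A_r$, take the segment from $v$ to its parent $v'$ in $F_r$. If $v'$ is good, also take a segment of length at most $3r$ from $v'$ to $T_2$. Such a segment exists because $v'$ is the anchor of a kept ball. Traverse all these segments twice.

Since the roots are good, the segments of Step 3 connect every bad anchor to $T_2$. We thus obtain a tour that also visits all dropped balls. We return the shortest tour found, and report failure if there is none. As $k\eta^{-2d}=O((k/\varepsilon)^\kappa)$, the running time is as stated.

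Now suppose that $\mathrm{OPT}_G(\mathcal B)\le\Lambda$. Fix an optimal set $X^*\subseteq G$ and a shortest tour $T^*$ through it. The cost of Step 3 is at most
$$C=\sum_{r\text{ small}}\ \sum_{v\in A_r\text{ bad, not the root}}2\big(|v-v'|+3r\big).$$

**Claim 5.4.** *For a random shift, with probability at least $3/4$, all roots are good and $C=O(\varepsilon\Lambda)$.*

*Proof.* Let $r$ be a small class. An interval of length $6r$ contains at most $7r$ numbers from $\frac12+\mathbb Z$. Since $s_r$ divides $\Lambda$, each of them lies in $\frac12-a_i+s_r\mathbb Z$ with probability $1/s_r=\eta/r$. So each anchor is bad with probability at most $7d\eta$. In particular, some root is bad with probability at most $7dk\eta\le1/8$.

Every point of $A_r$ is within $3r$ of $T^*$. Hence $A_r$ is covered by $O(\Lambda/r)$ balls of radius $4r$, each containing $O(1)$ lattice points. Thus $|A_r|=O(\Lambda/r)$. Peeking from $T^*$ to all these anchors shows that $F_r$ has length $O(\Lambda)$. Therefore $\mathbb E[C]=O(k\eta\Lambda)=O(\varepsilon\Lambda)$. By Markov's inequality, $C\le8\,\mathbb E[C]$ with probability at least $7/8$. ◁

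Some shift satisfies both Claim 5.4 and Proposition 5.1 for $X^*$. The set $X^*$ almost visits every ball, so for this shift $\ell(T_1)\le(1+\varepsilon)\mathrm{OPT}_G(\mathcal B)\le2\Lambda$. Step 2 costs $O(k\eta^{c_d/2}\Lambda)=O(\varepsilon\Lambda)$, and Step 3 costs $O(\varepsilon\Lambda)$. ∎

### 5.3 General Instances

**Proof of Theorem 3.4.** Let the balls have centers $o_i$ and radii $\rho_i$. Minimizing $\max_i(|x-o_i|^2-\rho_i^2)$ is a convex quadratic program, and it yields a common point of the balls if there is one. So assume that $\mathrm{OPT}(\mathcal B)>0$.

Let $\Lambda$ be the smallest power of two that is at least $2dn/\varepsilon$. In each coordinate system from Lemma 3.3, apply Lemma 5.2 to $\mathcal B^+$. The family $\mathcal B^+$ still has $k$ scales, so it has at most $\min\{2k,1+\log\Lambda\}=O(k')$ classes. Extend each tour found by at most $n$ peeks, each of cost at most $4d$, so that it visits $\mathcal B$. Return the result that is shortest in the original coordinates.

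In the coordinate system promised by Lemma 3.3, we have $\mathrm{OPT}_G(\mathcal B^+)\le\Lambda/4+dn\le\Lambda$ and $\Lambda\le8\,\mathrm{OPT}(\mathcal B)$. The tour obtained there has length at most
$$\mathrm{OPT}(\mathcal B)+5dn+O(\varepsilon\Lambda)=(1+O(\varepsilon))\,\mathrm{OPT}(\mathcal B).$$
Dividing $\varepsilon$ by a suitable constant completes the proof. ∎

## 6 Inapproximability

Sections 6.1 and 6.2 construct the hard set systems. Section 6.3 turns them into families of balls, and Section 6.4 derives Theorem 1.3. Constants in this section may also depend on $m$ and $\alpha$.

Elbassioni, Gajjala, and Ray [15] proved that hitting boxes in $\mathbb R^3$ or halfspaces in $\mathbb R^6$ is NP-hard to approximate within any constant. We additionally need almost linear size and properties (E1) to (E3), so we give a direct construction.

### 6.1 A Colored Gadget

A *gadget* with $q$ colors is a set of $q\nu$ elements, $\nu$ of each color, with positions in $\mathbb Z^2$. Positions may coincide. A *rectangle* is the set of all elements whose positions lie in a product of two integer intervals. It *misses* a color if it has no element of that color.

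The next proof adapts the digit-by-digit exposure argument of Chen, Pach, Szegedy, and Tardos [8] and of Pach and Tardos [22].

**Lemma 6.1.** *For every $q$ there is a gadget with $q$ colors in which every set $X$ of elements is disjoint from some rectangle that misses at most $4|X|/\nu$ colors.*

**Proof.** Let $H=4q2^q$ and $\nu=2^H$. For each color and each $i\in\{0,\dots,\nu-1\}$, create one element with first coordinate $i$. We choose the $H$ bits of the second coordinates in $H$ rounds, starting with the most significant bit.

An *$h$-block* consists of $2^h$ consecutive integers in $\{0,\dots,\nu-1\}$, starting at a multiple of $2^h$. We maintain the following invariant after round $h$. For each color, each $h$-block, and each $w\in\{0,1\}^h$, exactly one element of that color has its first coordinate in the block and has received the prefix $w$.

In round $h$, each pair of an $h$-block $I$ and a string $w\in\{0,1\}^{h-1}$ defines a *group*. It consists of the elements with first coordinate in $I$ and prefix $w$. The $\nu/2$ groups partition the gadget. By the invariant, a group has one *left* and one *right* element of each color, one from each half of $I$. An independent fair coin decides which of the two receives the bit $0$, and the other receives the bit $1$. This preserves the invariant.

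Fix $X$. In each round, at least $\nu/4$ groups contain at most $4|X|/\nu$ elements of $X$. Such a group *succeeds* if its left elements in $X$ receive the bit $1$ and its other left elements receive the bit $0$. In that case, consider the rectangle given by the left half of $I$ and the prefix $w0$. It consists exactly of the left elements of the group outside $X$, so it is as required.

Conditioned on the earlier rounds, these groups succeed independently, each with probability $2^{-q}$. Hence the probability that no group ever succeeds is at most $\exp(-2^{-q}H\nu/4)=e^{-q\nu}$. A union bound over the $2^{q\nu}$ sets $X$ finishes the proof. ∎

### 6.2 From Formulas to Embedded Set Systems

We use the almost-linear-size two-query PCP of Moshkovitz and Raz. Its size exponent does not depend on the soundness, which is why our dimension does not depend on $\alpha$.

**Proposition 6.2 (Moshkovitz and Raz [21]).** *For every fixed $\sigma>0$, there are an integer $q$ and a polynomial-time algorithm with the following behavior. Given a 3-CNF formula $\varphi$, it outputs a bipartite multigraph $(U,V,E)$ with $|E|\le|\varphi|^{1+o(1)}$ and a relation $R_e\subseteq[q]^2$ for each edge $e$. A labeling $U\cup V\to[q]$ satisfies $e=uv$ if the labels of $u$ and $v$ form a pair in $R_e$. If $\varphi$ is satisfiable, some labeling satisfies all edges. Otherwise, every labeling satisfies at most $\sigma|E|$ edges.*

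**Proof of Lemma 3.5.** Apply Proposition 6.2 with $\sigma<1/(512\alpha^2)$, and delete isolated vertices. By adding labels that occur in no relation, we may assume $q>16\alpha$. Take the gadget of Lemma 6.1, which has constant size $\omega=q\nu$, and identify its colors with the labels. Put $K=|E|$ and $\tau_0=2K\nu$.

The set system follows the pattern of Lund and Yannakakis [19]. For each edge $uv$ with $u\in U$ and $v\in V$, create a *left* copy of the gadget owned by $u$ and a *right* copy owned by $v$. Let $P$ be the disjoint union of these $2K$ copies.

For each edge $e=uv$, consider every nonempty rectangle $A$ in any copy owned by $u$ and every nonempty rectangle $A'$ in any copy owned by $v$. Put $A\cup A'$ into $\mathcal S$ unless there is a pair $(c,c')\in R_e$ such that $A$ misses $c$ and $A'$ misses $c'$.

**Claim 6.3.** *If $\varphi$ is satisfiable, then $\tau(\mathcal S)\le\tau_0$. Otherwise $\tau(\mathcal S)>\alpha\tau_0$.*

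*Proof.* Given a labeling that satisfies all edges, select in each copy the $\nu$ elements whose color is the label of the owner. This is a hitting set of size $\tau_0$.

Conversely, let $X$ be a hitting set with $|X|\le\alpha\tau_0$. For each vertex $w$, choose a copy owned by $w$ that has the fewest elements of $X$, say $n_w$ many. By Lemma 6.1, this copy has a rectangle $A_w$ disjoint from $X$ whose set $L_w$ of missed colors has size at most $4n_w/\nu$.

We have $\sum_{uv\in E}(n_u+n_v)\le|X|\le2\alpha K\nu$. So at least half of the edges $e=uv$ satisfy $n_u+n_v\le4\alpha\nu$. For such an edge, $|L_u|,|L_v|\le16\alpha<q$, and so $A_u$ and $A_v$ are nonempty. Their union is disjoint from $X$ and therefore not in $\mathcal S$. Hence $R_e$ meets $L_u\times L_v$.

Give each vertex $w$ a uniformly random label from $L_w$, or any label if $L_w$ is empty. In expectation, at least $K/(2(16\alpha)^2)>\sigma K$ edges are satisfied. Thus $\varphi$ is satisfiable. ◁

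We now construct the embedding. Some coordinates identify a copy, and four further coordinates identify an element within it.

*Coordinates for copies.* Let $b=\max\{2,\lceil K^{1/m}\rceil\}$. Index the left copies by distinct vectors $g\in\{0,\dots,b-1\}^m$, and do the same for the right copies. Define
$$\Delta(g,g')=\sum_{j=1}^mb^j(g_j-g_j')^2.$$
If $\Delta(g,g')\le\lambda$, then $g$ and $g'$ agree in all positions $j$ with $b^j>\lambda$. Therefore
$$|\{g:\Delta(g,g')\le\lambda\}|\le\lambda\qquad\text{for all }g'\text{ and all }\lambda\ge1.\tag{3}$$
Moreover, $\Delta(g,g')=\langle w_g,\Psi(g')\rangle$ for the following vectors in $\mathbb R^{m+2}$:
$$\Psi(g)=\Big(b^2g_1,\dots,b^{m+1}g_m,\ \sum_jb^jg_j^2,\ b^{m+2}\Big),$$
$$w_g=\Big(-\frac{2g_1}b,\dots,-\frac{2g_m}b,\ 1,\ b^{-m-2}\sum_jb^jg_j^2\Big).$$
All entries of $w_g$ have absolute value at most $2$.

*Coordinates for elements.* We turn rectangles into halfspaces by exponential scaling, as in [22]. Put $\xi=4\omega$. For an element $p$ at position $(i,j)$ and a rectangle $A$ given by $[i_1,i_2]\times[j_1,j_2]$, let
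$$\chi(p)=(\xi^i,\xi^{-i},\xi^j,\xi^{-j}),\qquad u_A=\tfrac14(\xi^{-i_2},\xi^{i_1},\xi^{-j_2},\xi^{j_1}).$$
The product $\langle u_A,\chi(p)\rangle$ is positive. It is at most $1$ if $(i,j)\in[i_1,i_2]\times[j_1,j_2]$, and at least $\omega$ otherwise.

*The embedding.* For an element $p$ of a copy with index $g'$, let $Y_p=(\Psi(g'),\chi(p))\in\mathbb R^{m+6}$. Put $y_p=(Y_p,0)\in\mathbb R^{2m+12}$ if the copy is a left one, and $y_p=(0,Y_p)$ otherwise. For a rectangle $A$ in a copy with index $g$, let $h_A=(\omega w_g,u_A)$. For $S=A\cup A'\in\mathcal S$, define $f_S(y)=\langle(h_A,h_{A'}),y\rangle$.

Let $p$ lie in the left copy $g'$, and let the left part $A$ of $S$ lie in the copy $g$. The case of a right element is symmetric. Then
$$f_S(y_p)=\omega\,\Delta(g,g')+\langle u_A,\chi(p)\rangle.$$
This value is positive. It is at most $1$ if $p\in S$, and at least $\omega$ if $p\notin S$. In particular, the inequalities on the values in (E1) hold.

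For (E2), consider the sets $S$ with $f_S(y_p)\le\lambda$. If $\lambda<\omega$, they are all hit by $p$. If $\lambda\ge\omega$, then by (3) their left parts lie in at most $\lambda/\omega$ copies. These copies have at most $\lambda$ elements in total, and those elements form a hitting set.

For (E3), run through all vectors $g$ like a base-$b$ counter whose fastest digit is $g_1$. Digit $j$ makes $b^{m-j}$ sweeps from $0$ to $b-1$ and back to $0$. During one sweep, each of $b^{j+1}g_j$ and $b^jg_j^2$ has total variation at most $2b^{j+2}$. So the walk through the points $\Psi(g)$ has length $O(b^{m+2})$.

Make one such pass for each of the two sides and each of the $\omega$ elements of the gadget, skipping unused indices. All points $y_p$ have norm $O(b^{m+2})$, so the passes can be joined into a tour $\gamma$ of length $O(b^{m+2})=O(\tau_0^{1+2/m})$. Also $|P|=O(\tau_0)$.

Finally, the gradients of the functions $f_S$ are bounded by an integer constant. Multiply all points by this constant and divide all functions by it. Then move the origin to one of the points $y_p$. The values $f_S(y_p)$ do not change, and (E1) to (E3) hold for some $M=O(\tau_0^{1+2/m})$. ∎

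### 6.3 From Embedded Set Systems to Balls

**Proof of Lemma 3.6.** Write $\tau=\tau(\mathcal S)$. Put $s=tM$ and $r=t^2M$, so that $s^2=rM$. We write points as $(x,y,z)\in\mathbb R\times\mathbb R^D\times\mathbb R$. Let $\mathcal O$ be the open ball of radius $8r$ around the origin, and let $J$ be the segment from $(-8r,0,0)$ to $(8r,0,0)$. We first build a single level inside $\mathcal O$ and then iterate.

**The curve.** For $j\in[t]$, let $I_j=[(j-1)s,js]$. These intervals cover $[0,r]$. Define
$$\theta_j(x)=(x-(j-1)s)(x-js),\qquad\pi_j(x,y,z)=\frac{\theta_j(x)+|y|^2+z^2}{2r}-z.$$
The zero set of $\pi_j$ is a sphere. Over $I_j$, our curve will lie on this sphere.

Let $\Gamma(x)=(x,y(x),z(x))$ for $x\in[-8r,8r]$, where $y(x)=0$ and $z(x)=0$ outside $[0,r]$. On each $I_j$, let $y(x)$ traverse $\gamma$ once at constant speed, starting and ending at the origin, and put
$$z(x)=r-\sqrt{r^2-\theta_j(x)-|y(x)|^2}.$$
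Then $\pi_j(\Gamma(x))=0$ on $I_j$, and $z$ vanishes at both ends of $I_j$.

We have $|y(x)|\le M/2$ and $|y'(x)|\le1/t$. So on $I_j$, the function $\theta_j+|y|^2$ has absolute value at most $s^2/4$, and its derivative has absolute value at most $2s$. It follows that
$$|z(x)|\le\frac{s^2}{4r}=\frac M4,\qquad|z'(x)|\le\frac{2s}{2\sqrt{r^2/2}}=\frac{\sqrt2}t.$$
Hence $\Gamma$ has length at most $15r+r\sqrt{1+3/t^2}\le16r+2M$. Also $|\Gamma(x)|\le8r$ for all $x$.

**The balls.** For $j\in[t]$ and $S\in\mathcal S$, let
$$H_{j,S}(x,y,z)=\pi_j(x,y,z)+1+f_S(y),\qquad B_{j,S}=\{v\in\mathbb R^{D+2}:H_{j,S}(v)\le0\}.$$
Let $\mathcal A$ be the family of all sets $B_{j,S}$.

**Claim 6.4.** *Each $B_{j,S}$ is a ball with rational data, all of whose points are within $4r$ of the origin. Moreover:*

*(i) If $p\in S$ and $x\in I_j$ satisfy $y(x)=y_p$, then $(x,y_p,z(x)+4)\in B_{j,S}$.*

*(ii) For all $x\in[-8r,8r]$,*
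$$6\operatorname{dist}(\Gamma(x),B_{j,S})\ \ge\ 1+f_S(y(x))+\frac{\operatorname{dist}(x,I_j)^2}{2r}\ \ge\ 1.$$

*Proof.* At the point in (i), the value of $\pi_j$ is $(4z(x)+8)/r-4$. This is at most $-3$, because $r\ge9M$. By (E1), $H_{j,S}$ is negative there. This proves (i), and it shows that $B_{j,S}$ is nonempty.

Completing squares gives $2rH_{j,S}(v)=|v-o|^2-\rho^2$. Here $o=((j-\frac12)s,\,-r\nabla f_S,\,r)$, and $\rho^2$ is a positive rational. We have $|o|\le\sqrt3\,r$. At $v_0=(js,0,0)$, the function $H_{j,S}$ equals $1+f_S(0)>0$. Hence $\rho^2<|v_0-o|^2\le s^2/4+2r^2$, and so $\rho\le3r/2$. Thus $|o|+\rho\le4r$.

For (ii), we first show that $\pi_j(\Gamma(x))\ge\operatorname{dist}(x,I_j)^2/(2r)$. On $I_j$, both sides are zero. Outside $I_j$ we have $\theta_j(x)\ge\operatorname{dist}(x,I_j)^2$, and there are two cases.

- If $x\notin[0,r]$, then $\pi_j(\Gamma(x))=\theta_j(x)/(2r)$.
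- If $x\in I_i$ with $i\ne j$, then $\pi_i(\Gamma(x))=0$ and $\theta_i(x)\le0$. So $\pi_j(\Gamma(x))=(\theta_j(x)-\theta_i(x))/(2r)\ge\theta_j(x)/(2r)$.

The affine function $f_S$ is nonnegative at the vertices of $\gamma$, and hence on all of $\gamma$. Therefore $H_{j,S}(\Gamma(x))$ is at least the middle expression in (ii), which is at least $1$. On the other hand,
$$H_{j,S}(\Gamma(x))=\big(|\Gamma(x)-o|-\rho\big)\frac{|\Gamma(x)-o|+\rho}{2r}\le6\operatorname{dist}(\Gamma(x),B_{j,S}),$$
since $|\Gamma(x)|+|o|+\rho\le12r$. ◁

Let $\Omega=\{v\in\mathcal O:\operatorname{dist}(v,\Gamma)\ge1/12\}$. The next claim bounds the length of an arbitrary tour, which need not follow $\Gamma$. We charge the tour to regions whose size is proportional to their distance from $\Gamma$, in the spirit of the stratified grids in [13].

**Claim 6.5.** *If a tour $T$ visits all balls of $\mathcal A$ and has a point outside $\mathcal O$, then its part inside $\Omega$ has length at least $t\tau/192$.*

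*Proof.* For each $B\in\mathcal A$, pick $v_B\in T\cap B$ and put $\delta_B=\operatorname{dist}(v_B,\Gamma)$. By Claim 6.4, and since $\Gamma$ passes through the origin, we have $1/6\le\delta_B\le4r$. Let $C_B$ be the closed ball of radius $\delta_B/2$ around $v_B$. It is contained in $\Omega$.

Go through the balls $C_B$ in order of decreasing radius, and select each one that is disjoint from those selected before. Denote the selected balls by $C_i$, with centers $v_i$ and radii $\delta_i/2$. Assign each $B\in\mathcal A$ to an index $i$ such that $C_i$ meets $C_B$ and $\delta_i\ge\delta_B$. Then $|v_B-v_i|\le\delta_i$.

Fix $i$. Let $\Gamma(x_i)$ be a point of $\Gamma$ closest to $v_i$, and put $\lambda_i=12\delta_i\geq 2$. If $B_{j,S}$ is assigned to $i$, then it is within $2\delta_i$ of $\Gamma(x_i)$. By Claim 6.4(ii),
$$f_S(y(x_i))\le\lambda_i\qquad\text{and}\qquad\operatorname{dist}(x_i,I_j)\le\sqrt{2r\lambda_i}=s\sqrt{2\lambda_i/M}.$$
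The second inequality leaves at most $2\sqrt{2\lambda_i/M}+2$ values of $j$.

The point $y(x_i)$ lies on an edge of $\gamma$. Let $y_p$ be the nearer end of this edge. As $f_S$ is affine and nonnegative on the edge, the first inequality gives $f_S(y_p)\le2\lambda_i$. The element $p$ depends only on $i$. By (E2) and (E3), there is thus a set $X_i\subseteq P$ of size at most $\min\{2\lambda_i,M\}$ that meets $S$ whenever some $B_{j,S}$ is assigned to $i$.

For each $j\in[t]$, take the union of the sets $X_i$ over all $i$ to which some $B_{j,S}$ is assigned. This union is a hitting set of $\mathcal S$. Summing over $j$ and using $\min\{2\lambda_i,M\}\le\sqrt{2\lambda_iM}$, we obtain
$$t\tau\le\sum_i\Big(2\sqrt{2\lambda_i/M}+2\Big)\min\{2\lambda_i,M\}\le\sum_i8\lambda_i=96\sum_i\delta_i.$$
The tour passes through the center of each $C_i$ and also leaves $C_i$. So it has length at least $\delta_i/2$ inside $C_i$. The balls $C_i$ are disjoint, and the claim follows. ◁

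We next make room for smaller copies of the whole construction along $\Gamma$. Let $Q=1600r$.

**Claim 6.6.** *In polynomial time in $r$ and the input size, we can compute rational similarities $\psi_1,\dots,\psi_Q$ of ratio $1/Q$ with the following properties.*

*(i) The sets $\Omega,\psi_1(\mathcal O),\dots,\psi_Q(\mathcal O)$ are pairwise disjoint subsets of $\mathcal O$.*

*(ii) There is a walk $W$ between the ends of $J$ that traverses every segment $\psi_i(J)$, visits all balls of $\mathcal A$, and has length at most $16r+3M+10t\tau$.*

*Proof.* Split $[-8r,8r]$ into $Q$ intervals of length $1/100$, and inscribe the corresponding polygonal path in $\Gamma$. Each edge has length between $1/100$ and $2/100$. Let $\psi_i$ map $J$ to the segment of length $1/100$ in the middle of the $i$th edge.

The open balls $\psi_i(\mathcal O)$ have disjoint projections to the $x$-axis. Their points are within $3/200$ of $\Gamma$, so they avoid $\Omega$. Those over $[0,r]$ lie within $3r$ of the origin, and each of the others has a diameter contained in $J$. So all of them lie in $\mathcal O$, which proves (i).

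To make the maps rational, perturb those over $[0,r]$ slightly. Replace the center by a rational point with the same $x$-coordinate, and replace the direction by a rational unit vector. The reflection taking $e_1$ to a rational unit vector is a rational matrix. With $O(\log r)$ bits per number, we can preserve (i) and reroute the path through the segments $\psi_i(J)$ at a total extra cost of at most $1$, keeping all its vertices. The path then has length at most $16r+2M+1\le16r+3M$.

Let $X$ be a minimum hitting set. For each $p\in X$ and $j\in[t]$, choose $x\in I_j$ with $y(x)=y_p$. The point $(x,y_p,z(x)+4)$ is within distance $5$ of a vertex of the inscribed path. Add a peek to it from that vertex. By Claim 6.4(i), all balls of $\mathcal A$ are now visited. The peeks cost at most $10t\tau$. ◁

**The iteration.** For a word $w=i_1\dots i_h$ over $[Q]$, write $\psi_w=\psi_{i_1}\circ\dots\circ\psi_{i_h}$. The empty word gives the identity. Let $\mathcal B$ consist of the balls $\psi_w(B)$ for all $B\in\mathcal A$ and all words $w$ of length less than $t^2$, together with one end of $J$ as a ball of radius $0$. There are at most $Q^{t^2}t|\mathcal S|+1$ balls, and they can be computed in the stated time.

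For the upper bound, let $W_0=J$. Obtain $W_{h+1}$ from $W$ by replacing each segment $\psi_i(J)$ with $\psi_i(W_h)$. By induction, $W_h$ visits $\psi_w(B)$ for all $B\in\mathcal A$ and all words $w$ of length less than $h$. There are $Q$ maps of ratio $1/Q$, so
$$\ell(W_{h+1})=\ell(W)-16r+\ell(W_h)\le\ell(W_h)+3M+10t\tau.$$
Closing $W_{t^2}$ along $J$ gives a tour for $\mathcal B$ of length at most
$$32r+t^2(3M+10t\tau)=35t^2M+10t^3\tau.$$

For the lower bound, let $T$ visit $\mathcal B$, and let $w$ be a word of length $h<t^2$. The tour $T$ contains an end of $J$, which lies outside $\psi_w(\mathcal O)\subseteq\mathcal O$. So Claim 6.5 applies to $\psi_w^{-1}(T)$. It shows that $T$ has length at least $Q^{-h}t\tau/192$ inside $\psi_w(\Omega)$.

The sets $\psi_w(\Omega)$ are pairwise disjoint. Indeed, after removing the longest common prefix of two distinct words, the two sets lie in different members of the list in Claim 6.6(i). There are $Q^h$ words of length $h$, so each of the $t^2$ levels contributes at least $t\tau/192$. Hence $\ell(T)\ge t^3\tau/192$. ∎

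### 6.4 Consequences

We first record the reduction, which needs no complexity assumption.

**Corollary 6.7.** *Fix an integer $m\ge1$, a dimension $d\ge2m+14$, and $\alpha\ge1$. From a 3-CNF formula $\varphi$, we can compute in time $2^{|\varphi|^{4/m+o(1)}}$ a family $\mathcal B$ of balls in $\mathbb R^d$ and a number $L$. If $\varphi$ is satisfiable, then $\mathrm{OPT}(\mathcal B)\le L$. Otherwise $\mathrm{OPT}(\mathcal B)>\alpha L$.*

**Proof.** Apply Lemma 3.5 with $192\cdot45\,\alpha$ in place of $\alpha$. Then apply Lemma 3.6 with
$$t=\max\{3,\lceil M/\tau_0\rceil\}=O(\tau_0^{2/m}),$$
and put $L=45t^3\tau_0$. If $\varphi$ is satisfiable, then $M\le t\tau_0$ gives $\mathrm{OPT}(\mathcal B)\le10t^3\tau_0+35t^3\tau_0=L$. Otherwise, $\mathrm{OPT}(\mathcal B)\ge t^3\tau(\mathcal S)/192>\alpha L$. Up to polynomial factors, the running time is $2^{O(\tau_0^{4/m}\log\tau_0)}$, which is as claimed.

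For $d>2m+14$, keep the radii and pad the centers with zeros. Projecting a tour to the original subspace keeps it feasible and does not lengthen it, so the optimum is unchanged. ∎

**Proof of Theorem 1.3.** Suppose that $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$. As 3-SAT is NP-complete, there is some $\beta>0$ such that it cannot be decided in time $O(2^{|\varphi|^\beta})$. Put $c=\beta/13$ and $d_0=\max\{45,\lceil2/c\rceil\}$. For $d\ge d_0$, let $m=\lfloor(d-14)/2\rfloor$, which is at least $d/3$.

Assume that Ball-TSP in $\mathbb R^d$ has an $\alpha$-approximation, for some constant $\alpha$, running in time $2^{(\log N)^{cd}}$. Since $cd\ge2$, this covers every polynomial running time. Run it on the instance from Corollary 6.7 with gap $2\alpha$. The length of the returned tour reveals whether $\varphi$ is satisfiable. As $4cd/m\le12\beta/13$, the total time is at most $2^{|\varphi|^{12\beta/13+o(1)}}$. This contradicts the choice of $\beta$. ∎
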